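\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Exponential $p$-torsion growth]{Exponential $p$-torsion growth in regular towers of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large prime $p$ we construct a hyperbolic $3$-manifold with totally geodesic boundary, and a cofinal tower of regular covers in which the first homology relative to half of the boundary has $p$-torsion of linear rank. We deduce that the mod $p$ homology growth of a tower of closed hyperbolic $3$-manifolds is not determined by the cover to which the tower converges.
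\end{abstract}
\maketitle

\section{Introduction}

Let $\dots\to M_2\to M_1\to M$ be a tower of connected finite covers of a compact manifold, and let $d_n$ be the degree of $M_n\to M$. We call the tower \emph{regular} if each cover $M_n\to M$ is regular, and \emph{cofinal} if $\bigcap_n\pi_1M_n=1$. In a regular tower, the limit of $b_1(M_n;\Q)/d_n$ only depends on the group $\bigcap_n\pi_1M_n$ \cite{Lu94}. The torsion in $H_1(M_n;\Z)$ is much harder to understand.

For congruence towers of arithmetic hyperbolic $3$-manifolds, Bergeron and Venkatesh \cite{BV} predict that the order of the torsion grows exponentially, and L\^e \cite{Le} proved that their rate is an upper bound. In abelian towers the growth is governed by a Mahler measure \cite{SW}. This was used in \cite{BBG} to show that a random $3$-manifold with positive first Betti number has a cyclic tower with exponential torsion growth. Recent work shows that the choice of the tower matters. Guo \cite{Gu} found cofinal towers of cusped manifolds without any torsion, Kammeyer \cite{Ka} disproved the determinant approximation conjecture, and Ascari and Fruchter \cite{AF} found exponential growth in non-normal chains of graphs of free groups.

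The strongest way for the torsion to be exponentially large is that it contains $(\Z/p)^{cd_n}$ for a fixed prime $p$ and some $c>0$. Avramidi, Okun and Schreve \cite{AOS} showed that this happens in the second homology of certain right-angled Artin groups, for every cofinal regular tower. For a closed hyperbolic $3$-manifold, virtual fibering excludes it in any tower which eventually factors through each finite cover (see Chen \cite{Ch} for such results in all dimensions). It has been expected that the growth of mod $p$ Betti numbers does not depend on the cofinal regular tower; see \cite{Lu16}, and \cite{CE} for $p$-adic analytic towers of $3$-manifolds.

We show that this expectation is wrong for hyperbolic $3$-manifolds with boundary. Given a splitting $\partial W=\partial_-W\sqcup\partial_+W$ and a cover $W'\to W$, we write $\partial_\pm W'$ for the preimage of $\partial_\pm W$.

\begin{thm}\label{main1}
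For every sufficiently large prime $p$ there is a compact oriented hyperbolic $3$-manifold $W$, whose boundary consists of two homeomorphic totally geodesic surfaces $\partial_-W$ and $\partial_+W$, with the following properties.
\begin{enumerate}[a)]
\item There are $c>0$ and a cofinal regular tower $(W_n)$ of degrees $d_n$ such that for all large $n$
\[ (\Z/p)^{\lceil cd_n\rceil}\subset H_1(W_n,\partial_-W_n;\Z),\]
whereas $b_1(W_n,\partial_-W_n;\Q)=o(d_n)$.
\item There is a cofinal regular tower $(W_n')$ of degrees $d_n'$ such that
\[b_1(W'_n,\partial_-W'_n;\F_p)=o(d_n').\]
\end{enumerate}
\end{thm}

The theorem has two consequences for closed manifolds. The first is that L\"uck's approximation theorem fails for them in characteristic $p$.

\begin{thm}\label{main2}
For every sufficiently large prime $p$ there is a closed hyperbolic $3$-manifold $M$ with two regular towers $(M_n)$, $(M'_n)$ of degrees $d_n,d_n'$ such that $\bigcap_n\pi_1M_n=\bigcap_n\pi_1M'_n$ is a free group and
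\[\liminf_{n\to\infty}\frac{b_1(M_n;\F_p)}{d_n}>\lim_{n\to\infty}\frac{b_1(M'_n;\F_p)}{d'_n}.\]
The $p$-rank of the torsion of the first homology grows linearly in the first tower and sublinearly in the second.
\end{thm}

The second concerns infinite cyclic covers. For an orientation reversing homeomorphism $\varphi:\partial_+W\to\partial_-W$ let $N_\varphi$ be the closed manifold obtained by gluing with $\varphi$. Let $S\subset N_\varphi$ be the image of $\partial W$ and let $\sigma\in H^1(N_\varphi;\Z)$ be its dual class. Twisted Alexander polynomials for suitable finite covers detect the Thurston norm $x$ \cite{FV}. Modulo $p$, a cofinal regular tower need not detect it even asymptotically.

\begin{thm}\label{main3}
For every $\varphi$ the manifold $N_\varphi$ is hyperbolic, and there are $\varepsilon>0$ and a cofinal regular tower $(N_n)$ over $N_\varphi$ with the following property. If $\sigma_n$ is the pullback of $\sigma$ to $N_n$, then for all large $n$ the Alexander polynomial of $(N_n,\sigma_n)$ over $\F_p$ either vanishes or has degree at most $(1-\varepsilon)\,x(\sigma_n)$.
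\end{thm}

We fall short of deciding whether the absolute mod $p$ homology of a closed hyperbolic $3$-manifold can grow linearly in a cofinal regular tower. The homology in Theorem~\ref{main1} is relative, and the towers in Theorem~\ref{main2} are not cofinal. Moreover, the manifold $W$ is constructed for the purpose and depends on $p$.

\smallskip
The proof has an arithmetic and a topological part. In Section~\ref{sec:graphs} we produce a cofinal regular tower of finite graphs whose incidence matrices have a kernel of linear dimension modulo $p$. The graphs record how Moret-Bailly's rational curves \cite{MB} meet in the moduli space of abelian threefolds, and the kernel consists of values of Siegel modular forms. In Section~\ref{sec:manifold} we thicken the bottom graph to a handlebody whose relative chain complex is the incidence matrix, and we embed this handlebody malnormally into $W$. Wise's malnormal special quotient theorem then extends the tower of graphs to a cofinal regular tower of manifolds, at the cost of a constant factor. Section~\ref{sec:abelian} constructs the second tower, and Section~\ref{sec:finishing} puts the pieces together.

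\section{Covers of cobordisms and $3$-manifolds}\label{sec:setup}

This section fixes notation and collects the tools from topology and group theory. The letter $K$ always denotes a field.

By a \emph{cobordism} we mean a compact oriented $3$-manifold $X$ with a splitting $\partial X=\partial_-X\sqcup\partial_+X$ such that $\chi(\partial_-X)=\chi(\partial_+X)$ and every component of $X$ meets both parts. Finite covers of cobordisms, connected or not, are cobordisms. By duality, $H_i(X,\partial_-X;K)=0$ for $i\ne1,2$, and $\chi(X,\partial_-X)=0$. We put
\[h(X;K)=b_1(X,\partial_-X;K)=b_2(X,\partial_-X;K).\]

\begin{lemma}\label{lem:stack}
\begin{enumerate}[i)]
\item The torsion subgroup of $H_1(X,\partial_-X;\Z)$ has $p$-rank $h(X;\F_p)-h(X;\Q)$.
\item If $X$ is obtained from cobordisms $X_1,X_2$ by gluing $\partial_+X_1$ to $\partial_-X_2$, then
\[\max\{h(X_1;K),h(X_2;K)\}\le h(X;K)\le h(X_1;K)+h(X_2;K).\]
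\end{enumerate}
\end{lemma}
\begin{proof}
Part i) is the universal coefficient theorem. Part ii) follows from the exact sequence of the triple $(X,X_1,\partial_-X)$, which by excision reads
\begin{multline*}
0\to H_2(X_1,\partial_-)\to H_2(X,\partial_-)\to H_2(X_2,\partial_-)\\
\to H_1(X_1,\partial_-)\to H_1(X,\partial_-)\to H_1(X_2,\partial_-)\to0.\qedhere
\end{multline*}
\end{proof}

Let $X$ be a connected irreducible cobordism whose boundary components are incompressible and of genus at least two. It is \emph{taut} if $\partial_-X$ minimizes the Thurston norm in its homology class. Herrmann \cite[Theorem~1.1]{He} proved that this is equivalent to the vanishing of the $\ell^2$-Betti numbers of $(X,\partial_-X)$. Together with L\"uck's approximation theorem \cite{Lu94} this gives:

\begin{theorem}\label{thm:taut}
For $X$ as above and any cofinal regular tower $(X_n)$ of degrees $d_n$, the cobordism $X$ is taut if and only if $h(X_n;\Q)=o(d_n)$.
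\end{theorem}

The next lemma will be applied to Alexander modules.

\begin{lemma}\label{lem:pencil}
Let $A,B:U\to V$ be linear maps of finite dimensional $K$-vector spaces. If the cokernel $C$ of $A-sB:U[s^{\pm1}]\to V[s^{\pm1}]$ is finite dimensional, then $\dim V\le\dim U$ and $\dim C\le\rk A$.
\end{lemma}
\begin{proof}
Some minor $f(s)$ of $A-sB$ of size $\dim V$ is nonzero. The dimension of $C$ is at most the difference between the largest and the smallest exponent in $f$. Now $f$ has degree at most $\dim V$ and is divisible by $s^{\dim V-\rk A}$.
\end{proof}

A family of subgroups $G_i<G$ is \emph{malnormal} if $G_i\cap gG_jg^{-1}\neq1$ implies $i=j$ and $g\in G_i$. Call a vertex of a graph of groups \emph{rigid} if the incident edge groups form a malnormal family in its vertex group.

\begin{lemma}\label{lem:malnormal}
Let $G$ be the fundamental group of a finite graph of groups without loops, in which every edge has a rigid endpoint. Then every subgroup $\Z^2<G$ is conjugate into a vertex group. If all neighbors of a vertex $v$ are rigid, then $G_v$ is malnormal in $G$.
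\end{lemma}
\begin{proof}
A geodesic segment in the Bass--Serre tree with a rigid interior vertex has trivial pointwise stabilizer. This applies to the segment between two distinct lifts of $v$, which proves the second claim. It also applies to every segment of length three. A subgroup $\Z^2$ without a fixed vertex would act by translations on a line, with nontrivial kernel, and this is impossible.
\end{proof}

We can now prescribe a cofinal tower on a free subgroup, up to a bounded error.

\begin{proposition}\label{prop:extend}
Let $\Gamma$ be the fundamental group of a closed hyperbolic $3$-manifold and let $Z<\Gamma$ be finitely generated, free and malnormal. Let $Z_1>Z_2>\cdots$ be finite index normal subgroups of $Z$ with trivial intersection. Then there are a finite index normal subgroup $\dot Z$ of $Z$, indices $n_1<n_2<\cdots$, and finite index normal subgroups $\Gamma_1>\Gamma_2>\cdots$ of $\Gamma$ with trivial intersection, such that
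\[\Gamma_j\cap Z=Z_{n_j}\cap\dot Z\quad\text{for all }j.\]
\end{proposition}
\begin{proof}
The group $\Gamma$ is virtually compact special \cite{Ag13}. Since $Z$ is not a virtual fiber, it is quasiconvex by tameness and the covering theorem. We use two results on the quotients $\Gamma/\langle\langle J\rangle\rangle$, where $J$ is a finite index normal subgroup of $Z$.

First, by the malnormal special quotient theorem \cite{Wi,AGM} there is $\dot Z$ such that $\Gamma/\langle\langle J\rangle\rangle$ is virtually special, hence residually finite, whenever $J<\dot Z$. Second, by the Dehn filling theorem \cite{Os,GM}, for each finite set $E\subset\Gamma$ there is a finite subset of $Z\setminus\{1\}$ such that if $J$ avoids it, then both $E$ and $Z/J$ inject into $\Gamma/\langle\langle J\rangle\rangle$.

Exhaust $\Gamma$ by finite sets $E_j$ and apply these results to $J_j=Z_{n_j}\cap\dot Z$, with $n_j$ large. We obtain a finite quotient of $\Gamma/\langle\langle J_j\rangle\rangle$ into which $E_j$ and $Z/J_j$ inject. Its kernel in $\Gamma$ meets $Z$ in $J_j$. Let $\Gamma_j$ be the intersection of the first $j$ of these kernels.
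\end{proof}

\section{Graphs of small $p$-rank}\label{sec:graphs}

We call the two kinds of vertices of a bipartite graph \emph{points} and \emph{lines}. For a finite bipartite graph $\Theta$ without multiple edges, let $\nul(\Theta;K)$ be the dimension of the space of $K$-valued functions on the points which sum to zero over the neighbors of each line. This number only depends on the characteristic of $K$. In this section we prove the following.

\begin{proposition}\label{prop:graphs}
Let $p$ be a sufficiently large prime. There are a finite connected $(p^2+1)$-regular bipartite graph $\Theta$ and a cofinal regular tower $(\Theta_n)$ over it such that
\[\nul(\Theta_n;\F_p)\ge\deg(\Theta_n\to\Theta)\quad\text{for all }n.\]
\end{proposition}

In the language of coding theory, we find an algebraic geometry code inside a Tanner code \cite{Ta}. The idea of restricting modular forms to the superspecial locus is due to Serre, and to Ghitza \cite{Gh} in the Siegel case.

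\subsection{Siegel modular forms}
Let $p$ be odd and $k=\overline{\F}_p$. For $N=2^n\ge4$ let $\cA_N$ be the moduli scheme over $k$ of principally polarized abelian threefolds with symplectic level $N$ structure. It is smooth of dimension $6$, and $\cA_N\to\cA_4$ is finite \'etale. Let $\omega$ be the determinant of the Hodge bundle. We need two facts.
\begin{enumerate}[(1)]
\item There is an integer $m\geq 1$, independent of $p$, such that $\omega^m$ extends to an ample and globally generated line bundle on the minimal compactification $\cA_4^*$. Indeed, this holds over $\Z[\frac12,i]$ \cite[Chapter~V]{FC}.
\item Let $p\ge7$. For a suitable smooth projective toroidal compactification $Y$ of $\cA_N$ with boundary divisor $D$, we have $H^i(Y,\omega^j(-D))=0$ for all $i>0$ and $j\ge5$. This is the vanishing theorem of Lan and Suh \cite{LS}.
\end{enumerate}
All that matters is that these bounds do not depend on $p$ or $N$. The next proof is Mumford's regularity argument.

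\begin{lemma}\label{lem:interpolate}
Let $p\ge 6m+4$. For every $N$ and every $a\in\cA_4(k)$, a section of $\omega^{p+1}$ on $\cA_N$ can take arbitrarily prescribed values at the points above $a$.
\end{lemma}
\begin{proof}
Put $\cF_j=\omega^j(-D)$ and let $\pi:Y\to\cA_4^*$ be the natural map. Choose sections $s_0,\dots,s_6$ of $\omega^m$ on $\cA_4^*$ without common zero. Their pullbacks define an exact Koszul complex
\[0\to\cF_{j-6m}\to\dots\to\cF_{j-m}^{\oplus21}\to\cF_j^{\oplus7}\to\cF_{j+m}\to0.\]
For $j\ge6m+5$ no term has higher cohomology, by (2). Therefore
\[H^0(\cF_{j+m})=\sum_is_iH^0(\cF_j).\]

Trivialize $\omega$ at $a$, and let $V_j$ be the image of $H^0(\cF_j)$ in the space of functions on the finite set $\pi^{-1}(a)$. Each $s_i$ is constant on this set. Hence $V_{j+m}\subset V_j$ for $j\ge6m+5$, and so $V_{p+1+rm}\subset V_{p+1}$ for all $r\geq0$. For large $r$ the sheaf $\pi_*\cF_{p+1}\otimes\omega^{rm}$ is globally generated. As $\pi$ is finite \'etale over $a$, the space $V_{p+1+rm}$ then consists of all functions.
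\end{proof}

\subsection{A tree of rational curves}
Let $E$ be a supersingular elliptic curve over $k$, let $O=\End(E)$, and give $A=E^3$ the product polarization. Then $O_p=O\otimes\Z_p$ is the maximal order of the quaternion division algebra $B_p$ over $\Q_p$. Let $\Pi$ be a uniformizer, so that $O_p/\Pi=\F_{p^2}$. The polarization induces the standard Hermitian form on $\Hom(E,A)\otimes\Q_p=B_p^3$.

Let $T$ be the graph whose vertices are the $O_p$-lattices $L\subset B_p^3$ with $L\subset L^\vee\subset L\Pi^{-1}$, and whose edges are the proper inclusions. The form has Witt index one, and $T$ is the Bruhat--Tits tree of its unitary group \cite{AN}. The vertices are of two kinds.
\begin{itemize}
\item A \emph{point} is a lattice with $L=L^\vee$. Its neighbors correspond to the $p^3+1$ isotropic lines in the Hermitian space $L/L\Pi\cong\F_{p^2}^3$.
\item A \emph{line} is a lattice with $L^\vee/L\cong\F_{p^2}^2$. Its neighbors correspond to the $p^2+1$ lines in this symplectic plane.
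\end{itemize}

Let $\Lambda=\{\gamma\in M_3(O[\frac1p]):\gamma^*\gamma=1\}$, and let $\Lambda(N)$ be its principal congruence subgroup of level $N$. The unitary group is compact at the real place, so $\Lambda$ acts on $T$ with finite stabilizers and finite quotient. The group $\Lambda(4)$ is torsion free. It therefore acts freely and is finitely generated.

We use the standard dictionary between lattices and superspecial abelian varieties (see \cite{IKO}). A vertex $L$ determines a polarized abelian threefold $A_L$, together with a $p$-power quasi-isogeny $A\to A_L$ which respects the polarizations and identifies $\Hom(E,A_L)\otimes\Z_p$ with $L$. Fix compatible level $N$ structures on $A$ and transport them to $A_L$.

If $u$ is a point, then $A_u$ is principally polarized and defines $a_N(u)\in\cA_N(k)$. An isomorphism of polarized varieties $A_u\to A_{u'}$ is the same as an element of $\Lambda$ which carries $u$ to $u'$. Taking level structures into account, we get
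\begin{equation}\label{eq:orbits}
a_N(u)=a_N(u')\iff u'\in\Lambda(N)u.
\end{equation}

If $v$ is a line, then the polarization of $A_v$ has kernel $\alpha_p^2$. The subgroups $\alpha_p\subset\alpha_p^2$ are parametrized by a projective line $\PP_v$. Let $\mathcal G\subset A_v\times\PP_v$ be the universal subgroup. The quotient $\mathcal X=(A_v\times\PP_v)/\mathcal G$ is a principally polarized abelian scheme (\cite{MB}; see \cite[Section~3]{Ho} for arbitrary dimension). We obtain maps $\PP_v\to\cA_N$, compatible as $N$ varies. The neighbors $u$ of $v$ define $p^2+1$ distinct points of $\PP_v$, and these are mapped to the points $a_N(u)$. We have $\Lie\mathcal G=\cO(-1)$, and as in \cite{MB} there is an exact sequence
\[0\to\cO(-1)\to\cO^3\to\Lie\mathcal X\to\cO(-p)\to0,\]
whose last term is the Frobenius pullback of $\Lie\mathcal G$. Thus $\omega$ has degree $p-1$ on $\PP_v$, and
\begin{equation}\label{eq:degree}
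\omega^{p+1}|_{\PP_v}\cong\cO(p^2-1).
\end{equation}

\subsection{The graphs}
\begin{proof}[Proof of Proposition~\ref{prop:graphs}]
For a point $u$ let $C_u$ be the fiber of $\omega^{p+1}$ at $A_u$. For a line $v$ let $C_v$ be the cokernel of the evaluation map
\[H^0(\PP_v,\omega^{p+1})\to\bigoplus_{u\sim v}C_u.\]
By \eqref{eq:degree}, evaluation at any $p^2$ of the $p^2+1$ points is an isomorphism. Hence $C_v$ is one-dimensional, and each map $C_u\to C_v$ is an isomorphism. As $T$ is a tree, these maps identify all $C_u$ and $C_v$ with a single copy of $k$.

The construction is equivariant, so $\Lambda(4)$ acts on this copy of $k$ by a character. Since $\Lambda(4)$ is finitely generated and $k^\times$ is a torsion group, the kernel $\Lambda'$ of this character has finite index.

A section $f$ of $\omega^{p+1}$ on $\cA_N$ now defines a $k$-valued function $u\mapsto f(a_N(u))$ on the points of $T$, which is invariant under $\Lambda'\cap\Lambda(N)$. Restricting $f$ to $\PP_v$ shows that
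\begin{equation}\label{eq:check}
\sum_{u\sim v}f(a_N(u))=0\quad\text{for every line }v.
\end{equation}

It remains to discard some of the lines. Let $\Xi$ be the complete bipartite graph with $p^2+1$ points and $p^3+1$ lines. Its universal cover is $T$, so by Leighton's theorem \cite{Lei} the graphs $\Xi$ and $\Lambda'\backslash T$ have a common finite cover. Consider the subgraph of $\Xi$ spanned by all points and $p^2+1$ of the lines, and let $\Theta$ be a component of its preimage in the common cover. This graph is $(p^2+1)$-regular. The map $\Theta\to\Lambda'\backslash T$ is an immersion, and it is bijective on the edges at each line. Hence $Z=\pi_1\Theta$ is a subgroup of $\Lambda'$, and $\Theta=Z\backslash T'$ for a subtree $T'$ which contains all neighbors of each of its lines.

Put $Z_n=Z\cap\Lambda(2^n)$ and $\Theta_n=Z_n\backslash T'$ for $n\geq 2$. This is a cofinal regular tower. By \eqref{eq:check}, every section of $\omega^{p+1}$ on $\cA_{2^n}$ gives a function on the points of $\Theta_n$ which sums to zero around each line. Fix a point $u\in T'$. By \eqref{eq:orbits}, the points $a_{2^n}(\gamma u)$ with $\gamma\in Z/Z_n$ are distinct, and they all lie above $a_4(u)$. By Lemma~\ref{lem:interpolate} our functions take arbitrary values at the corresponding points of $\Theta_n$. Hence $\nul(\Theta_n;k)\ge[Z:Z_n]$.
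\end{proof}

\section{The manifold}\label{sec:manifold}

Fix $p$ and $\Theta$ as in Proposition~\ref{prop:graphs}, and put $w=p^2+1$. Since $\Theta$ is regular, it has the same number $r$ of points and of lines. We now realize its incidence matrix by a cobordism.

\subsection{A handlebody}
For each vertex of $\Theta$ take an oriented prism over a $2w$-gon. We call its top and bottom faces \emph{caps}. Its lateral faces are called \emph{gates} and \emph{free faces} in alternation, and the $w$ gates are labelled by the edges at the vertex. In the prism of a line, give the caps the sign $-$ and the free faces the sign $+$. In the prism of a point, give the caps the sign $+$ and the free faces the sign $-$.

For each edge of $\Theta$, glue the two gates with that label by an orientation reversing identification of squares which exchanges the horizontal and vertical directions. There are two such identifications, differing by a half turn, and we choose between them below. The result is an oriented handlebody $H$ with spine $\Theta$. Faces which become adjacent across a gate have the same sign. So $\partial H=R_-\cup R_+$, where $R_\pm$ is the union of the faces with sign $\pm$, and the two surfaces meet along a multicurve $\gamma$.

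\begin{lemma}\label{lem:handlebody}
Every component of $R_\pm$ has negative Euler characteristic and is $\pi_1$-injective in $H$, and $\chi(R_-)=\chi(R_+)$. For a suitable choice of identifications, every finite cover $H'\to H$, with corresponding cover $\Theta'\to\Theta$, satisfies
\[b_2(H',R'_-;K)=\nul(\Theta';K).\]
\end{lemma}
\begin{proof}
The surface $R_-$ retracts to a $w$-regular graph. Its vertices are the $2r$ caps of the line prisms, and its edges are the $rw$ free faces of the point prisms. Under the map to $\Theta$, an edge becomes a path of length two through two different gates of a point prism. The $w$ edges at a cap leave through $w$ different gates. So the map to $\Theta$ is an immersion, and hence $\pi_1$-injective on each component. The same argument applies to $R_+$, and $\chi(R_\pm)=2r-rw$.

Relative to $R_-$, a line prism is attached along its two caps, so it is a $1$-handle. A point prism is then attached along its whole lateral annulus, so it is a $2$-handle. It runs once over the $1$-handle of each adjacent line. Orient all handles. Changing an identification by a half turn reverses the sign of the corresponding incidence, so we can arrange that all signs are positive. Then the chain complex of $(H',R'_-)$ is the incidence matrix of $\Theta'$, in degrees two and one.
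\end{proof}

\subsection{Hyperbolization}
Let $F$ be a connected oriented surface of genus one with as many boundary components as $\gamma$ has components. Glue $F\times[0,1]$ to $H$ by identifying $\partial F\times[0,1]$ with a neighborhood of $\gamma$ in $\partial H$, so that the result $W_0$ is oriented and $F\times\{0\}$ is adjacent to $R_-$. Then $W_0$ is a cobordism. Its boundary surfaces $\partial_\pm W_0\cong R_\pm\cup F$ are connected and have the same genus $g\ge2$.

By Lemma~\ref{lem:handlebody} the gluing annuli are incompressible, so $W_0$ is irreducible. A compressing disk for $\partial_\pm W_0$ would meet these annuli in inessential circles and arcs. These can be removed by surgery, and the result contradicts the $\pi_1$-injectivity of $R_\pm$ in $H$ or of $F$ in $F\times[0,1]$. So $\partial W_0$ is incompressible. Collapsing $F\times[0,1]$ and using excision, we get
\begin{equation}\label{eq:W0}
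h(W_0';K)=\nul(\Theta';K)
\end{equation}
for every finite cover $W'_0$, where $\Theta'$ is the induced cover of $\Theta$.

By a theorem of Myers \cite{My} there is a cobordism $P$ between two surfaces of genus $g$ such that both inclusions $\partial_\pm P\to P$ are homology equivalences, and such that $P$ is irreducible, boundary irreducible, atoroidal and anannular. By Thurston's hyperbolization theorem, $P$ is hyperbolic with totally geodesic boundary. In particular, its two boundary groups form a malnormal family.

The cobordism $P$ is taut. Indeed, a surface homologous to $\partial_-P$ has a component $\Sigma$ which represents a nonzero multiple of $[\partial_-P]$. The cup product on $H^1(P;\Q)$, evaluated on $\Sigma$, has rank $2g$, so $\Sigma$ has genus at least $g$.

We define $W$ by stacking three cobordisms:
\[W=P\cup W_0\cup P.\]
Let $N_\varphi$ and $S\subset N_\varphi$ be as in the introduction.

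\begin{proposition}\label{prop:W}
\begin{enumerate}[i)]
\item $W$ is hyperbolic with totally geodesic boundary, and every $N_\varphi$ is hyperbolic.
\item $Z=\pi_1H$ is a malnormal subgroup of $\pi_1N_\varphi$.
\item Every finite cover $W'$ of $W$ satisfies $h(W';K)\ge\nul(\Theta';K)$.
\item Every cofinal regular tower over $W$ satisfies $h(W_n;\Q)=o(d_n)$.
\item The surface $S$ minimizes the Thurston norm in $N_\varphi$, and it is not a virtual fiber.
\end{enumerate}
\end{proposition}
\begin{proof}
In the splitting of $W_0$ into $H$ and $F\times[0,1]$, the second vertex is rigid. By Lemma~\ref{lem:malnormal}, $\pi_1W_0$ contains no $\Z^2$, and $Z$ is malnormal in it.

Both $N_\varphi$ and the double of $W$ are glued from copies of $W_0$ and $P$ along incompressible surfaces, so they are Haken. The copies of $P$ are rigid, and no two copies of $W_0$ are adjacent. By Lemma~\ref{lem:malnormal} their fundamental groups contain no $\Z^2$, and $\pi_1W_0$ is malnormal in $\pi_1N_\varphi$. This gives ii), and i) follows from hyperbolization.

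Part iii) follows from \eqref{eq:W0} and Lemma~\ref{lem:stack}. By the same lemma, it suffices to prove iv) for each of the three pieces. The preimage of a piece in $W_n$ consists of copies of one regular cover, and these covers form a cofinal tower. For $P$ we apply Theorem~\ref{thm:taut}. For $W_0$ we use \eqref{eq:W0}. The induced covers of $\Theta$ are $w$-regular graphs with girth tending to infinity. By McKay's theorem \cite{McK} their spectral measures converge to a measure without atoms, so their rational nullity is $o(d_n)$.

By iv) and Theorem~\ref{thm:taut}, $W$ is taut. Hence $S$ is norm minimizing \cite{Ga}. It is not a virtual fiber because $W$ is not an interval bundle.
\end{proof}

\section{Abelian covers}\label{sec:abelian}

We next construct a tower in which the homology is small. The argument adapts those of Friedl--Kim \cite{FK} and Friedl--Vidussi \cite{FV} to a prescribed field. For a finite cover $N'$ of $N_\varphi$ let $S'$ be the preimage of $S$, let $W'$ be $N'$ cut along $S'$, and let $\sigma'$ be the pullback of $\sigma$. The Thurston norm is multiplicative in covers \cite{Ga}, so $x(\sigma')=|\chi(S')|$.

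\begin{lemma}\label{lem:product}
Suppose that $\sigma'$ lies in the closure of an open fibered cone of $N'$, and let $\psi$ be an integral class in this cone. With coefficients twisted by $t^\psi$, we have $H_*(W',\partial_-W';K(t))=0$.
\end{lemma}
\begin{proof}
For every integer $a\ge0$ the class $a\sigma'+\psi$ is fibered, with norm $a\,x(\sigma')+x(\psi)$. Twist the chain complex of $N'$ by $s^{\sigma'}t^\psi$. After substituting $s=t^a$ it is acyclic over $K(t)$, and its Reidemeister torsion has degree $x(a\sigma'+\psi)$. Here the degree of a Laurent polynomial is the difference of its extreme exponents, and degrees are subtracted in quotients.

It follows that the complex is acyclic over $K(s,t)$. Letting $a\to\infty$, we see that its torsion has degree $x(\sigma')$ in $s$. In other words, the modules $H_i(N';K(t)[s^{\pm1}])$ are torsion, and
\begin{equation}\label{eq:euler}
\sum_i(-1)^{i+1}\dim_{K(t)}H_i(N';K(t)[s^{\pm1}])=x(\sigma').
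\end{equation}
As these modules are torsion, the Mayer--Vietoris sequence breaks into short exact sequences
\[0\to H_i(S')[s^{\pm1}]\xrightarrow{\iota_--s\iota_+}H_i(W')[s^{\pm1}]\to H_i(N';K(t)[s^{\pm1}])\to0,\]
where the first two terms have coefficients in $K(t)$. In particular, $H_i(S')$ and $H_i(W')$ have the same dimension.

The class $\psi$ is nonzero on each component of $S'$, since $S$ is not a virtual fiber. So $H_*(S';K(t))$ is concentrated in degree one, where it has dimension $x(\sigma')$. Now \eqref{eq:euler} and Lemma~\ref{lem:pencil} give $\rk\iota_-\ge x(\sigma')$. Thus $\iota_-$ is an isomorphism in all degrees.
\end{proof}

\begin{proposition}\label{prop:small}
For every field $K$ there is a cofinal regular tower $(W'_n)$ over $W$, of degrees $d'_n$, with $h(W'_n;K)=o(d'_n)$.
\end{proposition}
\begin{proof}
Fix $\varphi$. By Agol's theorems \cite{Ag08,Ag13}, the pullback of $\sigma$ to some finite cover of $N_\varphi$ lies in the closure of a fibered cone. This persists in further covers. So any finite cover of $N_\varphi$ is covered by a regular cover $N'$ to which Lemma~\ref{lem:product} applies.

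Write $H_1(N';\Z)/\mathrm{torsion}=\Z^b$. The chain complex of $(W',\partial_-W')$ over $K[\Z^b]$ has an acyclic specialization, so it is acyclic over the fraction field. Therefore its homology over $K[(\Z/q)^b]$ has dimension $o(q^b)$ as $q\to\infty$ \cite{LLS}. The corresponding covers of $N'$ are characteristic, and hence regular over $N_\varphi$.

We have shown that any finite cover of $N_\varphi$ is covered by a regular cover $N''$ for which $h(W'';K)/\deg(N''\to N_\varphi)$ is as small as we like. By induction we get a cofinal regular tower over $N_\varphi$ along which this ratio tends to zero. Its restriction to $\pi_1W$ is the required tower.
\end{proof}

\section{Finishing the proof}\label{sec:finishing}

All three theorems rest on the following statement.

\begin{proposition}\label{prop:large}
For every $\varphi$ there are $\delta>0$ and a cofinal regular tower $(N_j)$ over $N_\varphi$ such that the preimage $\widehat W_j$ of $W$ in $N_j$, cut open along the preimage of $S$, satisfies
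\[h(\widehat W_j;\F_p)\ge\delta\deg(N_j\to N_\varphi)\quad\text{for all }j.\]
\end{proposition}
\begin{proof}
Put $\Gamma=\pi_1N_\varphi$ and $Z_n=\pi_1\Theta_n$. By Proposition~\ref{prop:W} we may apply Proposition~\ref{prop:extend}. Let $N_j$ be the cover with group $\Gamma_j$, and put $J=\Gamma_j\cap Z=Z_{n_j}\cap\dot Z$.

The cover of $\Theta$ induced by $N_j$ consists of $[\Gamma:\Gamma_j]/[Z:J]$ copies of the connected cover $\Theta_J$ with group $J$. Functions which sum to zero around each line pull back from $\Theta_{n_j}$ to $\Theta_J$. So Proposition~\ref{prop:graphs} gives
\[\nul(\Theta_J;\F_p)\ge[Z:Z_{n_j}]\ge\frac{[Z:J]}{[Z:\dot Z]}.\]
By Proposition~\ref{prop:W}~iii), the claim holds with $\delta=1/[Z:\dot Z]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Fix any $\varphi$, and let $W_n$ be the cover of $W$ with group $\Gamma_n\cap\pi_1W$. These covers form a cofinal regular tower. Since $\widehat W_n$ is a disjoint union of copies of $W_n$, we have $h(W_n;\F_p)\ge\delta d_n$. On the other hand, $h(W_n;\Q)=o(d_n)$ by Proposition~\ref{prop:W}~iv). Now Lemma~\ref{lem:stack}~i) gives a) for any $c<\delta$. Part b) is Proposition~\ref{prop:small}.
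\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $e_-,e_+$ be a basis of $(\Z/2)^2$. For a connected cover $X$ of $W$, let $M(X)$ be the quotient of $X\times(\Z/2)^2$ in which $(y,e)$ is identified with $(y,e+e_\pm)$ for $y\in\partial_\pm X$. Then $M=M(W)$ is a closed hyperbolic manifold. The projection $M\to W$ is surjective on fundamental groups, and $M(X)\to M$ is the pullback of $X\to W$.

Thus $M_n=M(W_n)$ and $M'_n=M(W'_n)$ are regular towers. In both, the intersection of the fundamental groups is $\pi_1M(\widetilde W)$, where $\widetilde W$ is the universal cover. The manifold $M(\widetilde W)$ consists of four contractible pieces glued along disjoint planes, so this group is free.

Let $X$ have finite degree $d$, and let $K$ be $\Q$ or $\F_p$. Decomposing under the characters of $(\Z/2)^2$ gives
\[H_1(M(X))=H_1(X)\oplus H_1(X,\partial_-X)\oplus H_1(X,\partial_+X)\oplus H_1(X,\partial X).\]
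By duality and the value of the Euler characteristic,
\[b_1(M(X);K)=d\,|\chi(W)|+1+2b_2(X;K)+2h(X;K).\]
Moreover $b_2(X;K)\le h(X;K)+b_0(\partial_-X)$, and $b_0(\partial_-X)=o(d)$ along any cofinal regular tower. So along both towers we have
\[2h(X;K)\le b_1(M(X);K)-d\,|\chi(W)|\le4h(X;K)+o(d).\]
It follows that $b_1(M_n;\Q)/d_n$, $b_1(M'_n;\Q)/d'_n$ and $b_1(M'_n;\F_p)/d'_n$ all converge to $|\chi(W)|$, while $b_1(M_n;\F_p)/d_n\ge|\chi(W)|+2\delta$. The statement about torsion follows from the universal coefficient theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Take the tower from Proposition~\ref{prop:large}. Let $d$ be the degree of $N_n$ and let $S_n$ be the preimage of $S$. The Alexander polynomial over $\F_p$ is the order of $H_1(N_n;\F_p[s^{\pm1}])$, with coefficients twisted by $\sigma_n$. Suppose that it is nonzero. Then this module is torsion, and its dimension is the degree of the polynomial. By the Mayer--Vietoris sequence it is the cokernel of $\iota_--s\iota_+$, where $\iota_\pm:H_1(S_n;\F_p)\to H_1(\widehat W_n;\F_p)$.

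The exact sequence of the pair shows that the cokernel of $\iota_-$ has dimension at least $h(\widehat W_n;\F_p)-b_0(S_n)$. By both parts of Lemma~\ref{lem:pencil}, the degree of the polynomial is therefore at most
\[\rk\iota_-\le b_1(S_n)+b_0(S_n)-\delta d=|\chi(S_n)|+3b_0(S_n)-\delta d.\]
We have $|\chi(S_n)|=d\,|\chi(S)|=x(\sigma_n)$ and $b_0(S_n)=o(d)$. Hence any positive $\varepsilon<\delta/|\chi(S)|$ has the required property.
\end{proof}

\begin{thebibliography}{AGM}
\small
\bibitem[AN]{AN} P. Abramenko, G. Nebe, \emph{Lattice chain models for affine buildings of classical type}, Math. Ann. 322 (2002).
\bibitem[Ag08]{Ag08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).
\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18 (2013).
\bibitem[AGM]{AGM} I. Agol, D. Groves, J. Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).
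\bibitem[AF]{AF} D. Ascari, J. Fruchter, \emph{Homological torsion growth in non-normal chains of graphs of free groups}, arXiv:2509.15075.
\bibitem[AOS]{AOS} G. Avramidi, B. Okun, K. Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).
\bibitem[B+]{BBG} H. Baik, D. Bauer, I. Gekhtman, U. Hamenst\"adt, S. Hensel, T. Kastenholz, B. Petri, D. Valenzuela, \emph{Exponential torsion growth for random 3-manifolds}, IMRN (2018).
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).
\bibitem[CE]{CE} F. Calegari, M. Emerton, \emph{Mod-$p$ cohomology growth in $p$-adic analytic towers of 3-manifolds}, Groups Geom. Dyn. 5 (2011).
\bibitem[Ch]{Ch} J. G. Chen, \emph{The $\F_p$-Singer conjecture for hyperbolic manifolds}, arXiv:2612.35185.
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
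\bibitem[FK]{FK} S. Friedl, T. Kim, \emph{Taut sutured manifolds and twisted homology}, Math. Res. Lett. 20 (2013).
\bibitem[FV]{FV} S. Friedl, S. Vidussi, \emph{The Thurston norm and twisted Alexander polynomials}, J. Reine Angew. Math. 707 (2015).
\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem[Gh]{Gh} A. Ghitza, \emph{Hecke eigenvalues of Siegel modular forms (mod $p$) and of algebraic modular forms}, J. Number Theory 106 (2004).
\bibitem[GM]{GM} D. Groves, J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).
\bibitem[Gu]{Gu} Q. Guo, \emph{Cofinal towers with vanishing homology torsion}, arXiv:2608.06601.
\bibitem[He]{He} G. Herrmann, \emph{Sutured manifolds and $L^2$-Betti numbers}, arXiv:1804.09519.
\bibitem[Ho]{Ho} M. Hoeve, \emph{Ekedahl--Oort strata in the supersingular locus}, arXiv:0802.4012.
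\bibitem[IKO]{IKO} T. Ibukiyama, T. Katsura, F. Oort, \emph{Supersingular curves of genus two and class numbers}, Compositio Math. 57 (1986).
\bibitem[Ka]{Ka} H. Kammeyer, \emph{A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.
\bibitem[LS]{LS} K.-W. Lan, J. Suh, \emph{Liftability of mod $p$ cusp forms of parallel weights}, IMRN (2011).
\bibitem[Le]{Le} T. L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018).
\bibitem[Lei]{Lei} F. T. Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B 33 (1982).
\bibitem[LLS]{LLS} P. Linnell, W. L\"uck, T. Schick, \emph{The limit of $\F_p$-Betti numbers of a tower of finite covers with amenable fundamental groups}, Proc. Amer. Math. Soc. 139 (2011).
\bibitem[L\"u94]{Lu94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).
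\bibitem[L\"u16]{Lu16} W. L\"uck, \emph{Approximating $L^2$-invariants by their classical counterparts}, EMS Surv. Math. Sci. 3 (2016).
\bibitem[McK]{McK} B. McKay, \emph{The expected eigenvalue distribution of a large regular graph}, Linear Algebra Appl. 40 (1981).
\bibitem[MB]{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque 86 (1981).
\bibitem[My]{My} R. Myers, \emph{Homology cobordisms, link concordances, and hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983).
\bibitem[Os]{Os} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem[SW]{SW} D. Silver, S. Williams, \emph{Mahler measure, links and homology growth}, Topology 41 (2002).
\bibitem[Ta]{Ta} R. M. Tanner, \emph{A recursive approach to low complexity codes}, IEEE Trans. Inform. Theory 27 (1981).
\bibitem[Wi]{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, 2021.
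\end{thebibliography}

\end{document}
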